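# Proper Learning of Decision Trees under Dependent Inputs using Total Indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proper learner for decision trees must return a decision tree. With membership queries, almost polynomial time is known to suffice for uniform inputs. For arbitrarily dependent inputs, the best running time has remained quasi-polynomial, and no lower bound has excluded a polynomial-time learner that may return a polynomially larger tree. We address both gaps. We run forward selection with total Sobol' indices at each observation, rank the factors by how often they are selected, and eliminate the others from the tree. This learns trees of depth $O(\log n)$ on $n$ factors to error $\epsilon$, under every distribution, in time $\epsilon^{-O(1)}n^{O(\log\log n+\sqrt{\log(1/\epsilon)})}$. The same bound holds for all trees of polynomial size under uniform inputs when $\epsilon\ge n^{-O(1)}$, where the previous exponent was linear in $\log(1/\epsilon)$. We then prove that, unless W[1] has randomized fixed-parameter algorithms, no polynomial-time proper learner with queries exists for general trees, whatever the size of its output and even for error $0.49$.

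## 1 Introduction

A basic task in machine learning is to replace a black-box classifier by a decision tree that agrees with it on the data of interest. When the black box is itself a tree with $s$ leaves on $n$ binary factors, and can be evaluated at any input, this is *proper learning with membership queries*. Ehrenfeucht and Haussler (1989) solve it for every input distribution in time $n^{O(\log s)}$, without using queries. Bshouty (1993) uses queries to reach polynomial time, but his output is not a tree. Whether a tree can be produced in polynomial time is a question that dates from that work (see also Mehta and Raghavan, 2002).

For uniform inputs, Blanc et al. (2022a) obtain time $\mathrm{poly}(n)(s/\epsilon)^{O(\log((\log s)/\epsilon))}$ by searching only over influential factors. With $s=\mathrm{poly}(n)$, this is $n^{O(\log\log n)}$ for constant error and $n^{O(\log n)}$ for inverse polynomial error. Their analysis relies on independence. For trees of depth $d$ under an arbitrary distribution, the best bound we know of is $\mathrm{poly}(n,1/\epsilon)\,2^{O(d^2)}$, obtained by finding the fewer than $2^d$ relevant factors and searching over them. At $d=\log n$ this is again $n^{O(\log n)}$.

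On the negative side, Koch et al. (2023b) show that learning with queries is NP-hard if the output must have at most $s$ leaves, and Koch et al. (2024a) extend this to $Cs$ leaves for each constant $C$. They leave open the case in which any tree of polynomial size is acceptable. Superpolynomial lower bounds for that case are known without queries (Alekhnovich et al., 2008; Koch et al., 2023a, 2024b). In those reductions the target depends on the solution of the hard instance, so queries cannot be answered.

Our algorithm has a parallel in sensitivity analysis. Huang and Joseph (2024) use the equality between the total Sobol' index of a set of factors and the predictive accuracy lost by omitting them. They estimate it from neighboring inputs and combine it with forward selection and backward elimination. They also argue that, under dependence, factors should be selected first and ranked afterwards. Like them, we run forward selection with total indices, but separately at every observation. To our knowledge, the following three results are new.

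1. Trees of depth $d$ can be learned by trees of depth $d$, under every distribution, in time $\mathrm{poly}(n)(d/\epsilon)^{O(d)}$ (Corollary 1).
2. If the output may be deeper, $\log(1/\epsilon)$ in the exponent improves to $\sqrt{\log(1/\epsilon)}$. This also holds for trees of any depth under uniform and other well-spread inputs (Corollaries 1 and 2).
3. General trees cannot be properly learned with queries in polynomial time, under a standard assumption of parameterized complexity (Theorem 2). This closes the case left open by Koch et al.

Several tools are borrowed. The analysis of forward selection follows Blanc et al. (2020), the accumulation of disjoint blocks follows Nisan (1991), and the prune-then-search plan is that of Blanc et al. (2022a). The reweighting is boosting (Freund and Schapire, 1997). The lower bound starts from the coding problem used by Koch et al. (2024b). It also uses linear secret sharing (Karchmer and Wigderson, 1993), coset coding (Ozarow and Wyner, 1984), and a way of making a function total that resembles those of Göös et al. (2015) and Aaronson et al. (2016).

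Section 2 reviews trees and total indices. Section 3 selects factors at a single input, and Section 4 assembles the selections into a tree. Section 5 proves the lower bound, and Section 6 closes with some remarks.

## 2 Decision Trees and Total Sobol' Indices

### 2.1 Proper Learning

Let $f:\{0,1\}^n\to\{-1,1\}$ be computed by an unknown decision tree $\mathcal T$. The *size* of a tree is its number of leaves. The root has depth zero, and no path reads a factor twice. We identify a node with the subcube of inputs that reach it.

The learner may evaluate $f$ anywhere, and may draw independent samples from an unknown distribution $\mu$. It must output a decision tree $h$, whose error is $\mu(h\ne f)$.

### 2.2 Total Sobol' Effects

Let $Z$ be uniform on a subcube and let $g$ be a $\pm1$-valued function on it. For a set $u$ of factors,
$$
\min_{h}\ \mathbb E\{g(Z)-h(Z_u)\}^2=\mathbb E[\mathrm{Var}\{g(Z)\mid Z_u\}].
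$$
Thus the loss from keeping only $u$ is the total Sobol' effect of the other factors (Huang and Joseph, 2024, Theorem 1). The total effect of one factor is
$$
T_i(g)=\mathbb E[\mathrm{Var}\{g(Z)\mid Z_{-i}\}]=\mathbb P\{g(Z)\ne g(Z^{\oplus i})\},
$$
where $Z^{\oplus i}$ is $Z$ with coordinate $i$ flipped. Queries supply this neighbor exactly. Hence $T_i(g)$ can be estimated to accuracy $t$, with failure probability $\delta$, from $O(t^{-2}\log(2/\delta))$ pairs.

We use the inequality of O'Donnell et al. (2005): if a tree computes $g$ and reads factor $i$ with probability $q_i$ under $Z$, then $\mathrm{Var}(g)\le\sum_iq_iT_i(g)$. The sum $\sum_iq_i$ is the expected depth. It equals the entropy of the leaf reached, so it is at most $\log_2s$ for a tree of size $s$. Therefore
$$
\mathrm{Var}(g)\le \sum_iT_i(g),\qquad \mathrm{Var}(g)\le(\log_2s)\max_iT_i(g). \tag{1}
$$

## 3 Selecting Factors at a Single Input

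In this section and the next, $d\ge1$ is an integer and $\mathcal T$ has size $s\le2^d$. Put
$$
\zeta=2^{-2d-1},\qquad D=3d+2,\qquad L=8D^3 .
$$

### 3.1 Forward Selection on a Subcube

*Forward selection* starts from a given subcube and repeats the following step $L$ times, or until no factor is free. Estimate the total effect of each free factor, for $f$ restricted to the current subcube, to accuracy $\zeta/(4D)$. Select the factor with the largest estimate, and fix it to a uniformly random value. Let $\rho$ be the final subcube and $f_\rho$ the restriction of $f$ to it.

**Lemma 1.** *If the estimates always have the stated accuracy, then $\mathbb E\,\mathrm{Var}(f_\rho)\le\zeta$.*

The proof is in Appendix A.

### 3.2 Extension to a Given Input

Lemma 1 concerns a random path, whereas an observation from $\mu$ can lie anywhere. Say that $u$ *certifies* $x$ if every leaf of $\mathcal T$ of depth at most $d$ that meets the subcube $\{z:z_u=x_u\}$ has label $f(x)$. To find such a set, we repeatedly use forward selection to locate a subcube with the opposite label. We call the procedure `LOFT`, for LOcal Forward selection with Total indices.

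> **Algorithm 1** (`LOFT`). **Input:** $x$, $d$, and a failure probability $\delta$.
>
> 1. Set $u\leftarrow\emptyset$, and repeat steps 2–4 at most $d$ times.
> 2. Run forward selection from $\{z:z_u=x_u\}$ independently $\lceil2^{d+1}\log(2d/\delta)\rceil$ times.
> 3. For each resulting $\rho$, estimate the proportion $p_\rho$ of its points with $f\ne f(x)$, to accuracy $2^{-d-2}$.
> 4. If some estimate is at least $1-2^{-d-1}$, add to $u$ the factors selected in one such run. Otherwise stop.
>
> **Output:** $u(x)=u$.

**Lemma 2.** *`LOFT` runs in time $\mathrm{poly}(n,2^d,\log(1/\delta))$ and returns a set of at most $dL$ factors. If the leaf of $x$ has depth at most $d$, this set certifies $x$ with probability at least $1-\delta$.*

*Proof.* Take enough samples that all estimates are accurate except with probability $\delta/2$. This fits within the stated time. We may then analyze the run in which every inaccurate estimate is replaced by the exact value.

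Let $P$ be the set of factors on the path of $x$. A subcube accepted in step 4 has $p_\rho>1-2^{-d}$. Suppose none of its newly selected factors belongs to $P$. Then the leaf of $x$ occupies a proportion at least $2^{-d}$ of $\rho$, a contradiction. So each acceptance adds a new element of $P$ to $u$. After $d$ acceptances we have $P\subseteq u$, and $u$ certifies $x$.

It remains to bound the probability of stopping too early. If $u$ does not certify $x$, a leaf of depth at most $d$ with the opposite label meets $\{z:z_u=x_u\}$. Since the selected factors receive uniform values, $\mathbb Ep_\rho\ge2^{-d}$. Lemma 1 gives $\mathbb E\{4p_\rho(1-p_\rho)\}\le\zeta$, so
$$
\mathbb E\big[p_\rho\mathbf 1\{1-p_\rho>2^{-d-2}\}\big]\le2^{d+2}\,\mathbb E\{p_\rho(1-p_\rho)\}\le2^{-d-1}.
$$
Consequently $p_\rho\ge1-2^{-d-2}$ with probability at least $2^{-d-1}$, and such a run passes the test in step 4. The round therefore stops wrongly with probability at most $\delta/(2d)$. There are at most $d$ rounds. ∎

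## 4 Rethinking Split Importance

Neither of the two obvious importance measures identifies the useful splits under dependence. If $X_1=X_2$ almost surely, both factors have total index zero under $\mu$, even when $f$ is determined by $X_1$. Indices under the uniform distribution avoid this problem but ignore $\mu$. Every factor of a conjunction of $d$ bits has total effect $2^{1-d}$, yet all are needed when $\mu$ is concentrated near the all-ones input. We instead measure importance by the frequency with which `LOFT` selects a factor.

### 4.1 Backward Elimination in the Target Tree

Let $\mathcal S$ be a sample with positive weights $w$, and let $\mathcal S_\rho$ be its part in a subcube $\rho$. Given $\theta\in(0,1)$, call a free factor $i$ *important at* $\rho$ if
$$
w\{x\in\mathcal S_\rho:i\in u(x)\}>\theta\,w(\mathcal S_\rho).
$$
Since $|u(x)|\le dL$, at most $dL/\theta$ factors are important at any $\rho$. A tree is *admissible* if it has depth at most $d$ and each internal node reads a factor important at that node.

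To cover deep targets as well, call $x$ *exposed* if $\mathcal T$ has an internal node at depth $d$ whose path disagrees with $x$ on at most $\log_2s$ factors. An unexposed input reaches a leaf of depth at most $d$. If $\mathcal T$ has depth at most $d$, no input is exposed.

**Lemma 3.** *Suppose $u(x)$ certifies every unexposed $x\in\mathcal S$. Then some admissible tree misclassifies weight at most*
$$
\theta d\,w(\mathcal S)+w\{x\in\mathcal S:x\text{ is exposed}\}.
$$

*Proof.* Walk down $\mathcal T$, keeping track of the current node $\nu$ and of the subcube $\rho$ defined by the answers actually read. At a leaf, output its label. At an internal node of depth $d$, output $1$. At any other node, let $i$ be its factor and proceed as follows.

- If $i$ is important at $\rho$, read it, update $\rho$, and move to the corresponding child.
- Otherwise *eliminate* the node: move to a child with the fewest leaves, without changing $\rho$.

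This defines an admissible tree. Each elimination at least halves the number of leaves below the current node, so a walk makes at most $\log_2s\le d$ eliminations.

The path followed in $\mathcal T$ agrees with $x$ except possibly at eliminated nodes. If $x$ is unexposed, the walk therefore ends at a leaf of depth at most $d$. If no eliminated factor belongs to $u(x)$, that leaf meets $\{z:z_{u(x)}=x_{u(x)}\}$, and its label is $f(x)$.

Now fix a state $(\nu,\rho)$ at which a factor is eliminated. All decisions in the walk are determined by the answers read, so the observations reaching this state are exactly $\mathcal S_\rho$. Those whose set $u(x)$ contains the eliminated factor have weight at most $\theta w(\mathcal S_\rho)$. In the sum over such states, each observation is counted at most $d$ times. This gives the bound. ∎

The proof never resamples a coordinate of an observation, which is why independence is not needed.

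### 4.2 The Learning Algorithm

An admissible tree of smallest weighted error can be found by recursion. At a subcube $\rho$, compare the two constant labels with each split on an important factor, solving both children recursively. The recursion visits $O((2dL/\theta)^d)$ subcubes. Adding $R$ rounds of reweighting gives `TRIM`, for Tree Recovery by Importance and Majority.

> **Algorithm 2** (`TRIM`). **Input:** $d$, $\epsilon$, and $R$.
>
> 1. Set $\tau=\frac14(\epsilon/2)^{2/R}$ and $\theta=\tau/(2d)$. Draw $m=\lceil C2^{Rd}\log(n+2)/\epsilon\rceil$ observations, where $C$ is a large absolute constant.
> 2. Give each observation weight one, and compute $u(x)$ by `LOFT` with $\delta=1/(100m)$.
> 3. For $t=1,\dots,R$, find an admissible tree $h_t$ of smallest weighted error. Then multiply the weights of its misclassified observations by $1/\tau$.
>
> **Output:** the tree that evaluates $h_1,\dots,h_R$ in turn and returns their majority, breaking ties arbitrarily.

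**Theorem 1.** *Let $0<\epsilon\le1/2$, and let $R$ be an integer with $1\le R\le\log_2(2/\epsilon)$. Suppose $\mathcal T$ has size at most $2^d$ and $\mu(\text{exposed})\le\epsilon^4/1000$. With probability at least $0.9$, `TRIM` returns a tree of depth at most $Rd$ and error at most $\epsilon$. Its running time is*
$$
(n/\epsilon)^{O(1)}\big(d\,2^R\epsilon^{-1/R}\big)^{O(d)} .
$$

*Proof.* Note that $\tau^R=4^{-R}(\epsilon/2)^2\ge\epsilon^4/16$. The following three events hold together with probability at least $0.9$.

- The proportion of exposed observations is at most $\epsilon^4/32\le\tau^R/2$. By Markov's inequality, this fails with probability at most $0.032$.
- Every unexposed observation is certified. By Lemma 2, this fails with probability at most $0.01$.
- Every tree of depth at most $Rd$ with sample error at most $\epsilon/2$ has error at most $\epsilon$. There are at most $(n+2)^{2^{Rd+1}}$ such trees. One with error above $\epsilon$ has sample error at most $\epsilon/2$ with probability at most $e^{-\epsilon m/8}$. So this fails with probability at most $0.01$.

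At the start of each round, all weights lie in $[1,\tau^{1-R}]$. The exposed observations thus have weight at most $m\tau/2\le\tau w(\mathcal S)/2$. By Lemma 3, $h_t$ misclassifies weight at most $\tau w(\mathcal S)$, and so the update at most doubles the total weight.

The final total weight is at most $2^Rm$. An observation misclassified by the majority has weight at least $\tau^{-R/2}$. Hence the sample error is at most $2^R\tau^{R/2}=\epsilon/2$, and the error is at most $\epsilon$.

The running time follows from Lemma 2, the choice of $m$, and $2dL/\theta=O(d^5\epsilon^{-2/R})$. ∎

Taking $R=1$ and $R=\lceil\sqrt{\log_2(1/\epsilon)}\rceil$ gives the two parts of the next result.

**Corollary 1.** *Under every distribution, trees of depth $d$ can be learned with queries to error $\epsilon$*

*(i) by trees of depth $d$, in time $n^{O(1)}(d/\epsilon)^{O(d)}$;*

*(ii) by trees of depth $O(d\sqrt{\log(1/\epsilon)})$, in time $(n/\epsilon)^{O(1)}2^{O(d\log d+d\sqrt{\log(1/\epsilon)})}$.*

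### 4.3 Extension to Well-Spread Inputs

Call $\mu$ *$\alpha$-spread*, for $\alpha\in[1/2,1)$, if every subcube that fixes $j$ factors has probability at most $\alpha^j$. Examples are the uniform distribution, product distributions with marginals bounded away from zero and one, and Ising models of bounded width.

**Corollary 2.** *Fix $\alpha$. Under every $\alpha$-spread distribution, trees of size $s\ge2$ and any depth can be properly learned with queries to error $\epsilon$ in time*
$$
n^{O(1)}(s/\epsilon)^{O(\log\log(s/\epsilon)+\sqrt{\log(1/\epsilon)})}.
$$

*Proof.* Put $\ell=\log_2s$ and $\lambda=\alpha^{-1/2}-1\in(0,1)$. A union bound over internal nodes and patterns of disagreement gives
$$
\mu(\text{exposed})\le s\sum_{j\le\ell}\binom dj\alpha^{d}\le s\,\lambda^{-\ell}(1+\lambda)^d\alpha^d=s\,\lambda^{-\ell}\alpha^{d/2}.
$$
This is at most $\epsilon^4/1000$ for some $d\ge\ell$ of order $\log(s/\epsilon)$. Apply Theorem 1 with $R=\lceil\sqrt{\log_2(1/\epsilon)}\rceil$. ∎

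For uniform inputs and $s,1/\epsilon\le\mathrm{poly}(n)$, this replaces $n^{O(\log n)}$ by $n^{O(\sqrt{\log n})}$.

## 5 Limits for Trees of Arbitrary Depth

We now allow both the tree and the distribution to be arbitrary. In this case selecting the right factors becomes computationally hard, even with queries.

**Theorem 2.** *Fix $\epsilon<1/2$. Suppose that, for some constant $c\ge1$, a learner with membership queries runs in time $(ns)^c$ and, for every distribution and every target of size at most $s$, returns a decision tree of error at most $\epsilon$ with probability at least $2/3$. Then every problem in W[1] has a bounded-error randomized fixed-parameter algorithm.*

That conclusion would refute the randomized Exponential Time Hypothesis. We reduce from the following decoding problem, whose input is $v_0,v_1,\dots,v_N\in\mathbb F_2^N$ and a parameter $k$.

- **Yes:** $v_0=\sum_{i\in H}v_i$ for some $H\subseteq\{1,\dots,N\}$ with $|H|\le k$.
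- **No:** $v_0$ is not in the span of any $\gamma k$ or fewer of $v_1,\dots,v_N$.

Distinguishing these cases is W[1]-hard for every constant $\gamma\ge1$ (Bhattacharyya et al., 2021). We have padded with zeros to make the dimension equal to the number of vectors, and we may assume $v_0\ne0$. Set
$$
\delta=\tfrac16(\tfrac12-\epsilon),\qquad G=\lceil45c/\delta\rceil,\qquad\gamma=4G,
$$
$$
b=\lceil\log_2N\rceil,\qquad a=\lceil b/(Gk)\rceil,\qquad r=\lceil2\log_2b\rceil .
$$
Throughout, $N$ is sufficiently large in terms of $k$, $c$ and $\epsilon$. Smaller instances are solved exhaustively in time bounded by a function of $k$.

### 5.1 Dependent Factors that Share a Secret

Draw a uniform matrix $\Lambda\in\mathbb F_2^{r\times a}$. By Hoeffding's inequality, with probability at least $1-2^re^{-a/8}=1-o(1)$, every sum of a nonempty set of rows has more than $a/4$ ones. Assume this holds. Then $\Lambda$ is onto. Moreover, if $\xi$ is uniform on a coset $\{\xi:\Lambda\xi=y\}$, any set of at most $a/4$ of its coordinates is uniformly distributed. Indeed, no nonzero parity of those coordinates lies in the row space, so each such parity is balanced.

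A *block* consists of $N$ symbols $\xi_1,\dots,\xi_N\in\mathbb F_2^a$. Define a distribution $Q$ on blocks as follows. Draw $Y\in\mathbb F_2^{r\times N}$ uniformly. Then draw the symbols independently and uniformly subject to $\Lambda\xi_i=Yv_i$. The *secret* of the block is $Yv_0$, and $Q_y$ denotes $Q$ conditioned on $Yv_0=y$.

**Lemma 4.**

*(i) An assignment to $j$ bits of a block has $Q$-probability at most $2^{-j/5}$.*

*(ii) In the Yes case, $\sum_{i\in H}\Lambda\xi_i=y$ on the support of $Q_y$.*

*(iii) In the No case, an assignment to at most $b$ bits has the same probability under $Q$ and every $Q_y$.*

*Proof.* Given $Y$, an assignment to $j_i\le a$ bits of $\xi_i$ has probability at most $2^{-\min(j_i,\lfloor a/4\rfloor)}\le2^{-j_i/5}$. Multiplying over $i$ proves (i). Part (ii) follows by linearity.

For (iii), let $J$ index the symbols with more than $a/4$ assigned bits. Then $|J|\le4b/a\le\gamma k$. Given $Y$, the assigned bits outside $J$ are uniform and independent of those in $J$. The conditional probability of the assignment thus depends on $Y$ only through $(Yv_i)_{i\in J}$. This family is independent of $Yv_0$, because $v_0$ is outside the span of $(v_i)_{i\in J}$. ∎

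In the terms of Section 2, consider predicting one bit of the secret. In the Yes case, a selection of about $b/G$ factors leaves the others with total index zero. In the No case, every selection of $b$ factors leaves the others with total index one.

### 5.2 A Target that Can Be Queried

The secret cannot serve as the target, since its value on an invalid block would depend on $H$. We use it only as a hint for evaluating a function that is defined without $H$.

For each $y\in\mathbb F_2^r$, let $\mathcal C_y$ be a list of $4^b$ independent draws from $Q_y$. The distribution $Q_y$ is uniform on an affine subspace. An assignment to at most $b$ bits therefore has probability zero or at least $2^{-b}$. By the Chernoff bound, except with probability $2^r(2Na+1)^b\exp(-\delta^22^b/2)=o(1)$,
$$
\text{the proportion of }\mathcal C_y\text{ matching }\sigma\text{ is at least }(1-\delta)Q_y(\sigma) \tag{2}
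$$
for all $y$ and all assignments $\sigma$ to at most $b$ bits. Assume (2) from now on.

A *candidate* is a pair $e=(j,y)\in\{1,\dots,G\}\times\mathbb F_2^r$. There are $M=G2^r\ge Gb^2$ candidates. An input consists of $G$ blocks and one bit for each unordered pair of candidates, which names the winner of a *duel* between them. Thus $n=GNa+\binom M2\le4^b$. Define
$$
f(x)=1\iff\text{some candidate }(j,y)\text{ wins all its duels and block }j\text{ belongs to }\mathcal C_y,
$$
and $f(x)=-1$ otherwise. The reduction can evaluate $f$ at every input in time $N^{O(1)}$.

**Lemma 5.** *In the Yes case, $f$ is computed by a tree of size at most $2^{6b}$.*

*Proof.* In each block $j$, read the symbols indexed by $H$, compute $y_j=\sum_{i\in H}\Lambda\xi_i$, and nominate $(j,y_j)$. This reads at most $Gka\le b+Gk$ bits. Run a knockout among the $G$ nominees, reading $G-1$ duels. By Lemma 4(ii), a candidate witnessing $f(x)=1$ is nominated, and it survives the knockout. It remains to test the survivor.

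The test asks whether its block and its duels form one of at most $4^b$ specified strings, each of length at most $n$. Read these bits in a fixed order, stopping when no string matches. This tree has at most $n4^b$ internal nodes. The total size is at most
$$
2^{b+Gk+G}(2^{4b}+1)\le2^{6b}.\qquad∎
$$

### 5.3 The Hard Distribution

Under $\mu_0$, the blocks are independent draws from $Q$ and the duels are independent fair bits. For $e=(j,y)$, obtain $\mu_e$ from $\mu_0$ by drawing block $j$ uniformly from the list $\mathcal C_y$ and making $e$ win all its duels. Let $\mu_1$ be the average of the $\mu_e$, and let $\mu=(\mu_0+\mu_1)/2$. Then
$$
\mu_1(f=1)=1,\qquad\mu_0(f=1)\le M2^{1-M}\le\delta .
$$

**Lemma 6.** *In the No case, every tree $h$ of size at most $2^{8cb}$ has $\mu(h\ne f)\ge1/2-3\delta$.*

*Proof.* Put $\Delta=45cb$. By Lemma 4(i), a leaf deeper than $\Delta$ has $\mu_0$-probability at most $2^{-9cb}$. Together, such leaves have $\mu_0$-probability at most $2^{-cb}\le\delta$.

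Fix a leaf $\nu$ of depth at most $\Delta$. Its path reads more than $b$ bits from at most $45c\le\delta G$ blocks. The duels it reads involve at most $2\Delta\le\delta M$ candidates. So at least $(1-2\delta)M$ candidates $e=(j,y)$ have both of the following properties: at most $b$ bits of block $j$ are read, and no duel of $e$ is read.

For such an $e$, the probabilities $\mu_e(\nu)$ and $\mu_0(\nu)$ are products that differ only in the term for block $j$. By (2) and Lemma 4(iii), $\mu_e(\nu)\ge(1-\delta)\mu_0(\nu)$. Averaging over candidates gives
$$
\mu_1(\nu)\ge(1-3\delta)\mu_0(\nu).
$$
Writing $\pi=\mu_0(h=1)$, we conclude that
$$
\mu(h\ne f)\ge\tfrac12(\pi-\delta)+\tfrac12(1-3\delta)(1-\pi-\delta)\ge\tfrac12-3\delta.\qquad∎
$$

*Proof of Theorem 2.* Construct $f$ and $\mu$, and run the learner with $s=2^{6b}$ for at most $(ns)^c\le2^{8cb}$ steps. Its queries and samples can be supplied without knowing $H$. Reject if it does not output a tree. Otherwise estimate the error of the tree to accuracy $\delta$, with failure probability at most $0.01$, and accept if the estimate is at most $\epsilon+\delta$.

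In the Yes case, Lemma 5 shows that we accept with probability at least $2/3-0.01-o(1)$. In the No case, the output has size at most $2^{8cb}$, so by Lemma 6 its error is at least $1/2-3\delta=\epsilon+3\delta$. We then accept with probability at most $0.01+o(1)$. Repetition gives bounded error.

The running time is $N^{O(c)}$, with an exponent that does not depend on $k$. This is a randomized fixed-parameter algorithm for a W[1]-hard problem. ∎

## 6 Conclusions

Selecting factors by total indices at each observation, and ranking them only afterwards, gives almost polynomial proper learning of logarithmic-depth trees at constant error, with no assumption on the inputs. For general trees and distributions, polynomial time is impossible under the assumption of Theorem 2, even with queries and an output of any size.

Our upper bounds assume that the target is exactly a tree, whereas the uniform-input algorithm of Blanc et al. (2022a) is agnostic and returns a tree of size at most $s$. Theorem 2 excludes polynomial time but does not show that $n^{O(\log s)}$ is optimal. It also uses deep targets and dependent inputs, so the question of polynomial time under uniform inputs (Blanc et al., 2022b) is not settled here.

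## Appendix A: Proof of Lemma 1

Let $g$ be a restriction of $f$. It is computed by a tree of size at most $s$. Write $I(g)=\sum_iT_i(g)$. Let $\mathrm{sens}(z)$ be the number of coordinates whose flip changes $g(z)$, which is at most the depth of the leaf of $z$. Let $\omega$ be the less likely value of $g$, and let $p$ be its probability, so that $\mathrm{Var}(g)=4p(1-p)\ge2p$.

Each pair of neighbors with different values has exactly one endpoint with value $\omega$. Separating the leaves deeper than $D$, and using that $j2^{-j}$ decreases for $j\ge2$, we obtain
$$
I(g)=2\,\mathbb E[\mathrm{sens}(Z)\mathbf 1\{g(Z)=\omega\}]\le2Dp+2sD2^{-D}\le D\,\mathrm{Var}(g)+D\zeta. \tag{3}
$$

Let $g_t$ be the restriction after $t$ steps, left unchanged once no factor is free. Put $\Phi_t=\mathbb EI(g_t)$ and $V_t=\mathbb E\,\mathrm{Var}(g_t)$. By the law of total variance, $V_t$ is nonincreasing.

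Fixing factor $i$ to a uniform value lowers $I(g)$ by exactly $T_i(g)$ in expectation. By (1) and the accuracy of the estimates, the selected factor has total effect at least $\mathrm{Var}(g_t)/D-\zeta/(2D)$. Hence
$$
\Phi_{t+1}\le\Phi_t-V_t/D+\zeta/(2D).
$$

Suppose $V_L>\zeta$. Then $V_t>\zeta$ for all $t\le L$, and (3) gives $\Phi_t\le2DV_t$. It follows that
$$
\Phi_{t+1}\le\Phi_t-\frac{V_t}{2D}\le\Big(1-\frac1{4D^2}\Big)\Phi_t .
$$
Also, $\Phi_0$ is at most the expected depth, so $\Phi_0\le\log_2s\le D$. By the first inequality in (1),
$$
V_L\le\Phi_L\le De^{-2D}\le2^{-D}\le\zeta,
$$
a contradiction. ∎
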